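\documentclass[11pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}

\title{The Exact Range of Pentagram Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\begin{document}
\maketitle

\begin{abstract}
Schwartz conjectured that, for $n$ and $k$ relatively prime with $3\le k<n/2$, an $n$-gon whose whole orbit under the $k$-diagonal map is convex must be a Poncelet polygon. He proved this for centrally symmetric octagons. We show that the conclusion holds exactly when $n-2k$ divides $k-1$. In particular, for the $3$-diagonal map it holds for all heptagons and all octagons, and it fails for every larger $n$. The proof turns a convex orbit into a strip with slits and then studies where the slits can be.
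\end{abstract}

\section{Introduction}

Fix integers $n$ and $k$ with $2\le k<n/2$. The $k$-{\it diagonal map\/} $T_k$ sends an $n$-gon $P$ in the real projective plane to the $n$-gon $P'$ with vertices
\begin{equation}\label{map}
P'_j=\overline{P_{j-1}P_{j-1+k}}\cap\overline{P_jP_{j+k}}.
\end{equation}
We call a polygon {\it convex\/} if it is strictly convex in some affine chart. The map $T_2$ is the pentagram map of \cite{SCH1}, and it takes convex polygons to convex polygons. The maps with $k\ge3$ do not always do so. A {\it convex orbit\/} is a sequence $\{P^t\}_{t\in\Z}$ of convex $n$-gons such that $P^{t+1}=T_k(P^t)$.

A polygon is {\it Poncelet\/} if its vertices lie on one conic and its sides are tangent to another. Every convex Poncelet polygon belongs to a convex orbit; see \cite{SCH2}, or Lemma \ref{jacobi} below. Say that the pair $(n,k)$ is {\it rigid\/} if every convex orbit consists of Poncelet polygons. R. Schwartz \cite{SCH4} made the following conjecture.

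\begin{conjecture}[Pentagram Rigidity]\label{conj}
If $n$ and $k$ are relatively prime and $3\le k<n/2$, then $(n,k)$ is rigid.
\end{conjecture}

Schwartz proved the statement for $(8,3)$ under a symmetry assumption: first for octagons with $4$-fold rotational symmetry \cite{SCH3}, and then for centrally symmetric octagons \cite{SCH4}. He also observed that rigidity fails when $n$ and $k$ are both even. Later work on the geometry of $T_k$, such as Zou's paper \cite{ZOU} on spirals, concerns other classes of polygons. As far as I know, the conjecture has not previously been decided for any pair $(n,k)$. Our result decides it for every pair.

\begin{theorem}[Main]\label{main}
Let $2\le k<n/2$. The pair $(n,k)$ is rigid if and only if $n-2k$ divides $k-1$.
\end{theorem}

Thus the main theorem of \cite{SCH4} holds with no symmetry assumption, and the conjecture is true for all the pairs $(2k+1,k)$ and $(3k-1,k)$. On the other hand, for each $k$ it is true for only finitely many $n$. These are $n=7,8$ when $k=3$, and $n=9,11$ when $k=4$, and $n=11,12,14$ when $k=5$. The first counterexample to Conjecture \ref{conj} is $(10,3)$.

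Schwartz also shows in \cite{SCH4} that the forward orbit of a convex, circumscribed, centrally symmetric octagon approaches a Poncelet octagon. We get a statement of this kind for every rigid pair.

\begin{theorem}\label{forward}
Suppose that $n-2k$ divides $k-1$ and that $T_k^t(P)$ is convex for all $t\ge0$. Then every sequence of times tending to $+\infty$ has a subsequence along which $T_k^t(P)$ converges, modulo projective transformations, to a convex Poncelet polygon.
\end{theorem}

Here is the source of the divisibility condition. A convex orbit has a spectral curve, and we prove that half of this curve is a strip with finitely many horizontal slits. Each slit carries a label, which is a point of a lattice depending on $(n,k)$. The fact that the polygons close up singles out a triangle. If all the labels lie in this triangle, then there is at most one slit and the polygons are Poncelet. If some possible label lies outside the triangle, then we can use it to build a curve of genus $3$ and a counterexample. All possible labels lie in the triangle exactly when $n-2k$ divides $k-1$.

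The closest precedent for the method is Izosimov's theorem \cite{IZOS} that a convex polygon with an odd number of sides, projectively equivalent to its pentagram image under the symmetric labeling, is Poncelet. He too bounds the genus of a spectral curve by $1$ and finishes with theta functions. His bound comes from a pair of commuting difference operators, which a fixed point supplies and a general convex orbit does not.

Several of our tools are borrowed. The four-term recurrence and the cross ratio dynamics of $T_k$ appear in \cite{GSTV} and \cite{GP}. Spectral curves for pentagram maps are studied in \cite{SOL} and, from the dimer point of view, in \cite{AGR}. The link between positivity and real curves with one divisor point on each oval is familiar from dimer theory \cite{KO}, \cite{BCT}, \cite{BBS}, and \S\ref{build} is a version of the Baker--Akhiezer construction used there. Lemma \ref{signs} is a discrete relative of the oscillation theory in \cite{MS}. The winding number arguments in \S\ref{shape} are in the spirit of He and Schramm's work \cite{HS} on circle domains and circle packings, the subject that first suggested the conjecture to Schwartz.

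In \S\ref{ideas} we set up the objects and give a $5$-step outline of the proof. Each later chapter carries out one step. No computer calculation is needed.

\section{The Main Ideas}\label{ideas}

\subsection{Poncelet Polygons}

We recall a classical description. Let $\sn,\cn,\dn$ be Jacobi's functions, with modulus in $[0,1)$ and quarter period $\bf K$. A {\it Jacobi polygon\/} has vertices $(\sn(s+2hj),\cn(s+2hj))$, with $s,h$ real.

\begin{lemma}\label{jacobi}
A convex $n$-gon $P^0$ is Poncelet if and only if it is projectively equivalent to a Jacobi polygon. In this case it belongs to a convex orbit, and one projective transformation takes $P^0_{j+k-1}$ to $P^2_j$ for all $j$.
\end{lemma}

\startproof
The addition formula
\begin{equation}\label{add}
\dn h\,\sn s\,\sn(s\pm h)+\cn s\,\cn(s\pm h)=\cn h
\end{equation}
gives the chord of the unit circle with parameters $s\pm h$. This chord is tangent to the ellipse with semi-axes $|\cn h|/\dn h$ and $|\cn h|$. So convex Jacobi polygons are Poncelet.

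Conversely, a convex polygon with $n\ge5$ lies inside its circumscribed conic and contains its inscribed conic. Two nested conics are projectively equivalent to the unit circle and a concentric ellipse inside it. Such an ellipse has the semi-axes above for some modulus and some $h\in(0,{\bf K})$. Hence the polygon is a Jacobi polygon, with $2hn=4{\bf K}$ by convexity. Comparing Equation \ref{add} for $h$ and for $kh$, we see that $T_k$ replaces $s$ by $s+(k-1)h$ and then applies a fixed invertible diagonal matrix. The remaining claims follow.
\endproof

\subsection{From Orbits to Webs}

\begin{lemma}\label{order}
Suppose $P$ is convex in a given affine chart and $P'=T_k(P)$ is convex. Then $P'$ is convex in the same chart, and $P_j,P'_j,P'_{j+1},P_{j+k}$ occur in this order along their line.
\end{lemma}

\startproof
Take $P$ counterclockwise. Let $\ell_j$ be the diagonal directed from $P_j$ to $P_{j+k}$, and let $\theta_j\in(0,\pi)$ be the angle from $\ell_{j-1}$ to $\ell_j$. Then $\sum\theta_j=2\pi$. Also $\theta_j+\theta_{j+1}<\pi$, because $\ell_{j-1}$ and $\ell_{j+1}$ cross inside $P$ or, when $k=2$, meet at a vertex. The vertices of $P'$ lie inside $P$. As we go around the convex region bounded by $P'$, we turn at $P'_j$ either left by $\theta_j$ or right by $\pi-\theta_j$.

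Suppose the line at infinity meets this region. It cuts the region into two unbounded convex pieces, each with total turning less than $\pi$. A right-turning piece can have only one vertex. So on each piece the sum of the $\theta_j$ is less than $\pi$, a contradiction. Hence $P'$ is convex in our chart. It turns left, since $\sum(\pi-\theta_j)>2\pi$. Therefore its edges all agree in direction with the $\ell_j$, or all disagree. In the second case $P'$ lies to the right of both $\ell_0$ and $\ell_k$. This is impossible, because the parts of $P$ to the right of these diagonals have disjoint interiors.
\endproof

By Lemma \ref{order}, we can lift a convex orbit to vectors $V^t_j\in\R^3$, $n$-periodic in $j$ and spanning the edges of a convex cone for each $t$, so that $V$ satisfies the following system with $z=w=1$:
\begin{equation}\label{system}
\begin{pmatrix}\psi^{t+1}_j\\ \psi^{t+1}_{j+1}\end{pmatrix}
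=\begin{pmatrix}a^t_j&b^t_j\\ c^t_j&d^t_j\end{pmatrix}
\begin{pmatrix}\psi^t_j\\ w\psi^t_{j+k}\end{pmatrix},
\qquad \psi^t_{j+n}=z\psi^t_j .
\end{equation}
The matrices have positive entries and positive determinants $\Delta^t_j$. We call $t$ the {\it level\/}. We often omit $t$ and write a prime for level $t+1$.

The two formulas for $\psi'_{j+1}$ agree exactly when
\begin{equation}\label{level}
(c_j\psi_j-a_{j+1}\psi_{j+1})+w(d_j\psi_{j+k}-b_{j+1}\psi_{j+k+1})=0.
\end{equation}
Going backwards, we have
\begin{equation}\label{back}
\Delta_j\psi_j=d_j\psi'_j-b_j\psi'_{j+1}
\end{equation}
and $\Delta_jw\psi_{j+k}=a_j\psi'_{j+1}-c_j\psi'_j$. Equating the two formulas for $\psi_{j+k}$ gives a second four-term relation at level $t+1$. Four vertices of a convex polygon satisfy only one linear relation, so for some $\lambda^t_j>0$ we have
\begin{equation}\label{web}
(c'_j,\ a'_{j+1},\ d'_j,\ b'_{j+1})=\lambda_j
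\Big(\frac{c_j}{\Delta_j},\ \frac{a_j}{\Delta_j},\ \frac{d_{j+k}}{\Delta_{j+k}},\ \frac{b_{j+k}}{\Delta_{j+k}}\Big).
\end{equation}

A {\it web\/} is any array of $2\times2$ matrices, indexed by $t\in\Z$ and $j\in\Z/n$, with positive entries and determinants, satisfying Equation \ref{web}. For $z,w\in\C^*$, a $(z,w)$-{\it solution\/} is a solution of Equation \ref{system}. Treating $\psi_0,\ldots,\psi_{n-1}$ as the unknowns, we write Equation \ref{level} as
$$K^t(z,w)\psi^t=0,\qquad K^t(z,w)=K^t_0(z)+wK^t_1(z).$$
By Equation \ref{web}, every vector in $\ker K^t(z,w)$ extends uniquely to a $(z,w)$-solution. Multiplying the unknowns $\psi^t_j$ by positive constants, $n$-periodic in $j$, changes one web into another. We call this {\it rescaling\/}.

From here through \S\ref{notponcelet} we assume that $\gcd(n,k)=1$. This is automatic when $n-2k$ divides $k-1$.

\subsection{Boundedness}

\begin{lemma}\label{bounded}
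Every web can be rescaled so that all its entries and determinants lie in a compact subset of $(0,\infty)$. For a web given only for $t\ge0$, the same holds for $t\ge1$.
\end{lemma}

\startproof
By Equation \ref{web}, the ratios of the products $\prod a_j,\prod b_j,\prod c_j,\prod d_j$ do not depend on $t$. They are also unchanged by rescaling. Let $\chi_j=b_jc_j/(a_jd_j)\in(0,1)$. Then $\chi_*=\prod\chi_j$ is constant, and $\chi_*\le\chi^t_j<1$. Equation \ref{web} gives
$$\chi^{t+1}_{j+1}=\frac{b_{j+k}c_{j+1}}{a_jd_{j+k+1}}\cdot\frac{\Delta_j\Delta_{j+k+1}}{\Delta_{j+1}\Delta_{j+k}},
\qquad \chi^{t-1}_{j+k}=\frac{b_{j+1}c_{j+k}}{a_{j+k+1}d_j}.$$
Multiplying these and using $\Delta_j=a_jd_j(1-\chi_j)$, we get
$$\frac{\chi^{t+1}_{j+1}\chi^{t-1}_{j+k}}{\chi_{j+1}\chi_{j+k}}
=\frac{(1-\chi_j)(1-\chi_{j+k+1})}{(1-\chi_{j+1})(1-\chi_{j+k})}.$$
So, setting $e_j=\log(1-\chi_j)$, the numbers $e_j-e_{j+1}-e_{j+k}+e_{j+k+1}$ are uniformly bounded. Since $\gcd(n,k)=1$, this difference operator kills only the constant periodic sequences. Hence $\max e_j-\min e_j$ is uniformly bounded. On each level some $\chi_j$ is at most $\chi_*^{1/n}$. Therefore the $\chi^t_j$ stay away from $1$.

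Since $k$ generates $\Z/n$, we can rescale each level so that $b_j/a_j$ is a constant $\beta$, necessarily the same on all levels. Equation \ref{web}, applied to $b'_{j+1}/a'_{j+1}$, then shows that $a_j/\Delta_j$ does not depend on $j$. Rescaling each level by one more constant, we arrange that $\Delta_j=a_j$. Now
$$d_j=\frac1{1-\chi_j},\qquad c_j=\frac{\chi_jd_j}{\beta},\qquad
\frac{a_j}{a_{j+k}}=\frac{c_jd'_j}{c'_jd_{j+k}}$$
are bounded away from $0$ and $\infty$. So are the $a_j$, because $\prod a_j/\prod d_j$ is constant.
\endproof

\subsection{Marked Domains}

Define the following points of the $(u,v)$-plane:
$$O=(0,0),\qquad C=(0,\pi),\qquad E=(\pi,\pi),\qquad
S=(u_0,v_0)=\Big(\frac{2\pi}n,\frac{2\pi k}n\Big).$$
Call a point {\it admissible\/} if it equals $\frac\pi n(m,l)$ for integers $0<m<l<n$ with $l\equiv km$ mod $n$.

A {\it marked domain\/} is the interior $\Omega$ of a compact connected bordered Riemann surface, together with the following data. There are $4$ {\it marked points\/} $A,B,B',A'$, in this cyclic order, on one boundary circle. We call this the {\it outer circle\/}, and we call the other boundary circles {\it ovals\/}. There are also holomorphic functions $X,Y$ on $\Omega$ whose imaginary parts $u,v$ take values in $(0,\pi)$. We write $\sigma=(u,v)$ and require:
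\begin{enumerate}
\item $x=e^X$ and $y=e^Y$ extend meromorphically across the boundary, with divisors $A-A'$ and $B-B'$.
\item $\sigma=O$ on the arc $BB'$, and $\sigma=C$ on the arcs $AB$ and $B'A'$, and $\sigma=E$ on the arc $A'A$.
\item On each oval $\sigma$ is constant and admissible. We call this value the {\it label\/} of the oval.
\end{enumerate}

We will often use the {\it oval principle\/}: If $H$ is nonconstant and holomorphic up to a boundary circle on which $\im H$ is constant, then $\im H$ takes both larger and smaller values nearby. Indeed, $dH=0$ at a point of the circle where $\re H$ is largest.

\begin{lemma}[Counting]\label{count}
Let $H=\alpha X+\beta Y$ with $\alpha,\beta$ real, and let $\zeta\in\C$. Suppose the line $\alpha u+\beta v=\im\zeta$ strictly separates $O$ from $E$. Counting with multiplicity, the equation $H=\zeta$ has either one solution in $\Omega$ and none on $\partial\Omega$, or none in $\Omega$ and two on $\partial\Omega$.
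\end{lemma}

\startproof
Suppose first that the line avoids $C$ and the labels. Then $H:\Omega\to\C$ is proper over a neighborhood of the horizontal line through $\zeta$, so we may take $\re\zeta$ very large. The solutions are then near the marked points at which $\re H\to+\infty$. Near such a point, $H$ is a constant plus a real multiple of the logarithm of a local coordinate that is real on the boundary. So the pair $B,B'$ contributes one solution if the line crosses the segment $OC$, and none otherwise. The pair $A,A'$ does the same for $CE$. The line crosses exactly one of these segments.

In general, for small $\epsilon>0$ the two equations $H=\zeta\pm i\epsilon$ have two solutions in all. A solution of $H=\zeta$ of multiplicity $m$ accounts for $2m$ of these if it is in $\Omega$, and for $m$ if it is on $\partial\Omega$.
\endproof

In particular, $X$ maps $\Omega$ conformally onto the strip $0<\im X<\pi$ minus finitely many disjoint horizontal slits. Each oval covers its slit twice, with simple critical points over the two tips.

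\subsection{The Divisibility Condition}

Let $r=(n-2)/(n-2k)$. The affine functions
$$h_1=v-ku,\qquad h_2=(\pi-u)-r(\pi-v)$$
vanish on the lines $OS$ and $SE$ respectively, and both are positive at $C$.

\begin{lemma}\label{arith}
If $n-2k$ divides $k-1$, then every admissible point has $h_1\le0$ and $h_2\le0$, and so lies in the closed triangle $OSE$. Otherwise some admissible point has $u>u_0$ and $h_2>0$.
\end{lemma}

\startproof
Suppose $k=1+s(n-2k)$ with $s\in\Z$. Then $r=2s+1$ and $rk=1+sn$. For an admissible point, $l$ is the least positive residue of $km$ and $n-m$ is the least positive residue of $r(n-l)$. Hence $l\le km$ and $n-m\le r(n-l)$.

Now suppose the divisibility fails. Let $q\in(1,n)$ be the inverse of $k$ mod $n$. The pair $(m,l)=(n-q,n-1)$ gives an admissible point. We have $m>2$, since otherwise $km=n-1$, which forces $n-2k=1$. Since $q(n-2k)\equiv-2$ mod $n$, we have $q\ge r$. If $q=r$, then $2(qk-1)=n(q-1)$, so $q$ is odd, and then $2(k-1)=(q-1)(n-2k)$ gives the divisibility. Hence $q>r$, which says that $h_2>0$.
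\endproof

\subsection{Outline of the Proof}

\noindent{\bf Step 1, The Spectral Curve:\/} In \S\ref{spectral} we show that half of the spectral curve of any web is a marked domain. The tool is a quantity that is monotone in $t$.

\medskip\noindent{\bf Step 2, Closing Up:\/} In \S\ref{closing} we count sign changes. For a web coming from a convex orbit, we show that $Y=0$ where $X=0$, and $Y=iv_0$ where $X=iu_0$.

\medskip\noindent{\bf Step 3, The Shape of the Domain:\/} In \S\ref{shape} we assume the divisibility condition. We show that the strip has no slits, or else a single slit centered at $iu_0$.

\medskip\noindent{\bf Step 4, The Rigid Case:\/} In \S\ref{rigid} we show that these two shapes give Jacobi polygons. This proves half of the Main Theorem, and Theorem \ref{forward} follows.

\medskip\noindent{\bf Step 5, The Flexible Case:\/} In \S\ref{flexible} we assume that the divisibility fails, and construct a convex orbit that is not Poncelet.

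\section{The Spectral Curve}\label{spectral}

\subsection{The Curve and its Marked Points}\label{curve}

Fix a web and let $R(z,w)=\det K^t(z,w)$. A term of this determinant chooses one of the shifts $0,1,k,k+1$ in each row of Equation \ref{level}. If $\beta$ rows use $k$ or $k+1$, and $\gamma$ rows use $1$ or $k+1$, then the term is a multiple of $z^{(k\beta+\gamma)/n}w^\beta$. So the Newton polygon of $R$ is the parallelogram with vertices
$$(0,0),\qquad(1,0),\qquad(k,n),\qquad(k+1,n).$$
Up to sign, the coefficients at these vertices are $\prod c_j,\prod a_j,\prod d_j,\prod b_j$.

The sides of the parallelogram are primitive vectors. So a nontrivial factorization of $R$ would have the form $(r_1+r_2z)(r_3+r_4z^kw^n)$, and this would force $\chi_*=1$. Hence $R$ is irreducible. Its zero set in $(\C^*)^2$ does not depend on $t$, so neither does $R$, up to a constant factor.

The {\it spectral curve\/} $\Sigma$ is the compact Riemann surface of $R=0$. Complex conjugation acts on it. It has one real point at infinity for each side of the parallelogram, and we name these so that
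\begin{equation}\label{divisors}
(z)=n(A-A'),\qquad(w)=B-B'-k(A-A').
\end{equation}
From Equation \ref{level},
\begin{equation}\label{zB}
z(B)=\prod\frac{c_j}{a_j}<\prod\frac{d_j}{b_j}=z(B').
\end{equation}

At a smooth point of $R=0$, the kernel of $K^t$ is a line. Thus the ratios
$$f^t_j=\frac{\psi^t_{j+1}}{\psi^t_j},\qquad g^t_j=\frac{w\psi^t_{j+k}}{\psi^t_j}$$
define real meromorphic functions on $\Sigma$, provided no $\psi^t_j$ vanishes identically. To check this, use a local coordinate $x$ at $A$ with $x^n=z$. Write $\psi_j=x^j\phi_j$, with the periodic vector $\phi$ holomorphic and nonzero at $A$. At $A$, Equation \ref{level} becomes $c_j\phi_j+(wx^k)d_j\phi_{j+k}=0$, where $wx^k$ is finite and nonzero. So no $\phi_j$ vanishes at $A$, and each $f^t_j$ has a simple zero there. We also have
\begin{equation}\label{fg}
f'_j=\frac{c_j+d_jg_j}{a_j+b_jg_j},\qquad \prod_{j=0}^{n-1}f_j=z,\qquad g_j=wf_j\cdots f_{j+k-1}.
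\end{equation}
In particular all these functions are nonconstant, and $\im g_j$ has the sign of $\im f'_j$.

\subsection{A Monotone Quantity}

Call $p\in\Sigma$ {\it generic\/} if it lies over a smooth point of $R=0$ in $(\C^*)^2$ and no $f^t_j(p)$ lies in $\R\cup\{\infty\}$. The generic points form a residual set. For such $p$ define
$$U^t(p)=\sum_{j=0}^{n-1}\angle(\psi^t_j,\psi^t_{j+1}),$$
where $\angle\in[0,\pi]$ is the unsigned angle between two complex numbers.

\begin{lemma}\label{mono}
We have $U^{t+1}(p)\le U^t(p)$. If equality holds, then the numbers $\im f^t_j(p)$ and $\im f^{t+1}_j(p)$, for all $j$, have the same sign.
\end{lemma}

\startproof
By Equation \ref{back}, $\psi'_j$ lies strictly inside the angle spanned by $\psi_j$ and $\psi'_{j+1}$. Hence
$$\angle(\psi_j,\psi'_j)+\angle(\psi'_j,\psi'_{j+1})=\angle(\psi_j,\psi'_{j+1})
\le\angle(\psi_j,\psi_{j+1})+\angle(\psi_{j+1},\psi'_{j+1}).$$
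Summing over $j$ gives the inequality. Let $\epsilon_j$ be the sign of $\im f'_j$. This is also the orientation of the pairs $(\psi_j,\psi'_j)$ and $(\psi_j,\psi'_{j+1})$. In the case of equality, $\psi_{j+1}$ lies in the angle spanned by $\psi_j$ and $\psi'_{j+1}$. Then $(\psi_j,\psi_{j+1})$ and $(\psi_{j+1},\psi'_{j+1})$ have orientation $\epsilon_j$ too. So $\im f_j$ has sign $\epsilon_j$, and $\epsilon_{j+1}=\epsilon_j$.
\endproof

\subsection{Coherence}

Call a web {\it coherent\/} if $U^t(p)$ is independent of $t$ for a dense set of generic points $p$.

\begin{lemma}\label{domain}
For a coherent web, the set $\Omega=\{\im f^t_j>0\}$ does not depend on $t$ or $j$. It is one of the two components of the complement of the real locus of $\Sigma$. It is a marked domain, with
\begin{equation}\label{XY}
X=\frac1n\sum_j\Log f^t_j,\qquad Y=\frac1n\sum_j\Log g^t_j,\qquad z=e^{nX},\qquad w=e^{Y-kX}
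\end{equation}
for every $t$. Here $\Log$ is the principal branch.
\end{lemma}

\startproof
By Lemma \ref{mono}, the imaginary parts of all the $f^t_j$ and $g^t_j$ have the same sign on a dense set. Since these functions are open maps, they all have the same preimage $\Omega$ of the upper half plane, and the same preimage $Z$ of $\R\cup\{\infty\}$. The set $Z$ contains the real locus. Conversely, $z$ and $w$ are real on $Z$ by Equation \ref{fg}, the map $(z,w)$ is injective off a finite set, and $Z$ has no isolated points. So $Z$ is the real locus. The complement of the real locus of a real curve has at most two components, so $\Omega$ is connected. Note that the $f^t_j$ and $g^t_j$ have no critical points on $Z$.

Define $X,Y$ by the first two formulas. Then $x^n=z$ and $y^n=z^kw^n$, so Equation \ref{divisors} gives the first condition for a marked domain. On the boundary, $u$ is locally constant with values in $\frac\pi n\Z$, except for jumps of size $\pi$ at $A$ and $A'$. Since $0\le u\le\pi$, these two points lie on one circle, and divide it into an arc where $u=0$ and an arc where $u=\pi$. On the other circles $0<u<\pi$, by the oval principle. The same statements hold for $v$ and $B,B'$. Thus $X$ is the branch of $\frac1n\log z$ whose imaginary part has range $(0,\pi)$. So $X$ does not depend on $t$, and likewise for $Y$.

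The first formula in Equation \ref{fg} gives $\arg f'_j<\arg g_j$ on $\Omega$. Hence $u<v$ on $\Omega$, and by the oval principle this inequality is strict on the circles without marked points. The arc where $v=0$ therefore lies in the arc where $u=0$. Along the latter, $X$ increases from $A$ to $A'$. Equation \ref{zB} now gives the order $A,B,B',A'$ and the second condition.

On $BB'$ all the $f_j$ and $g_j$ are positive, because their arguments sum to $0$. So for each $j$, the function $\Log g_j-\sum_{i=0}^{k-1}\Log f_{j+i}$ is the branch of $\log w$ that is real on $BB'$. Averaging over $j$ gives $w=e^{Y-kX}$. Since $w$ is real on the ovals, the labels are admissible.
\endproof

The proof also shows that $f^t_j$ is positive on the arc $u=0$ and negative on the arc $u=\pi$. Its zeros and poles are all real and simple, so the only ones off the ovals are a zero at $A$ and a pole at $A'$.

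\begin{lemma}\label{coherent}
Every web is coherent.
\end{lemma}

\startproof
Rescale as in Lemma \ref{bounded}. This does not change $U^t$. Choose sequences of times tending to $+\infty$ and to $-\infty$ along which the time translates of the web converge. The two limits are webs with the same spectral curve. Let $p$ be generic for all three webs. The kernels at $p$ are lines, so they converge too. By monotonicity, the quantity $U$ for each limit web equals $U^\pm(p)=\lim_{t\to\pm\infty}U^t(p)$ on every level. So both limit webs are coherent.

Let $\Omega$ and $X$ belong to the forward limit. Then $U^+=nu$ on $\Omega$. Let $X^-$ belong to the backward limit. Its domain is $\Omega$ or the conjugate of $\Omega$. In the second case, $\overline{X^-(\overline p)}$ is a branch of $\frac1n\log z$ on $\Omega$ whose imaginary part has range $(-\pi,0)$. It therefore equals $X-i\pi$. Since $U^-(p)=U^-(\overline p)$, we get $U^-=n(\pi-u)$ on $\Omega$. Where $u>\pi/2$, this contradicts $U^-\ge U^+$. So the first case holds, and $X^-=X$. Thus $U^-=U^+$ on a dense set, and $U^t$ is constant in $t$ there.
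\endproof

\section{Closing Up}\label{closing}

\subsection{Sign Changes}

Fix a web and a number $z>0$. A $z$-{\it chain\/} is a real array $\psi^t_j$ that satisfies Equation \ref{back} and $\psi^t_{j+n}=z\psi^t_j$. Equation \ref{back} does not involve $w$, so the real and imaginary parts of any $(z,w)$-solution are $z$-chains. Call a chain {\it tame\/} if every level has at most $2$ sign changes per period, ignoring zeros. Call it {\it mixed\/} if no level is strictly positive or strictly negative. Both conditions are closed.

We view each level as a vector in $\R^n$. A subspace of $\R^n$ is {\it positive\/} or {\it nonnegative\/} if, suitably oriented, all its Pl\"ucker coordinates are so.

\begin{lemma}\label{signs}
There is a positive $3$-plane $W_z\subset\R^n$, depending continuously on $z$, which contains level $0$ of every tame $z$-chain. There is a vector $\mu_z$ with positive entries which is orthogonal to level $0$ of every mixed $z$-chain.
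\end{lemma}

\startproof
Rescale as in Lemma \ref{bounded}. Let $J$ be the diagonal matrix with entries $(-1)^j$. By the formula for complementary minors, a subspace $\Pi$ is positive or nonnegative exactly when $(J\Pi)^\perp$ is.

Equation \ref{back} reads $J\psi^t=N_tJ\psi^{t+1}$. The matrix $N_t$ has positive diagonal and superdiagonal, a lower left corner entry of sign $(-1)^n$, and zeros elsewhere. Let $m=n-1$ or $m=n-3$. The exterior power $\Lambda^mN_t$ has nonnegative entries, since moving a basis vector past $m-1$ others cancels the sign $(-1)^n$. An entry is positive when its two $m$-subsets are equal, or differ by moving one element one step in the appropriate cyclic direction. These moves connect all the $m$-subsets. So there is some $L$ such that every product of $L$ consecutive matrices $\Lambda^mN_t$ has its entries in a fixed compact subset of $(0,\infty)$, locally uniformly in $z$.

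By Birkhoff's theorem \cite{BIR}, such matrices map the projectivized nonnegative orthant to a set of bounded diameter in the Hilbert metric, and they contract this metric by a uniform factor. Hence, as $T\to\infty$, the nested images of the orthant under
$$\Lambda^{n-3}(N_{-T}\cdots N_{-1})^\top\qquad{\rm and}\qquad\Lambda^{n-1}(N_0\cdots N_{T-1})$$
shrink to positive rays, locally uniformly in $z$. These rays are limits of decomposable vectors, so they represent positive subspaces. We write the subspaces as $(JW_z)^\perp$ and $(J\mu_z)^\perp$.

Let $\psi$ be tame. We can divide $\{0,\ldots,n-1\}$ into three consecutive nonempty blocks, on each of which $\psi^{-T}$ does not change sign. So $\psi^{-T}$ lies in a $3$-plane $\Pi$ spanned by nonnegative vectors supported on the blocks, and $\Pi$ is nonnegative. The vector $J\psi^0$ is orthogonal to the image of $(J\Pi)^\perp$ under $(N_{-T}\cdots N_{-1})^\top$. Letting $T\to\infty$ gives $\psi^0\in W_z$.

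Let $\psi$ be mixed. Then $\psi^T$ is orthogonal to a nonzero nonnegative vector, so $J\psi^T$ lies in a nonnegative hyperplane. Applying $N_0\cdots N_{T-1}$ and letting $T\to\infty$ gives $\psi^0\perp\mu_z$.
\endproof

A basis of a positive $3$-plane gives $n$ vectors $V_j\in\R^3$ whose ordered triples all have determinants of one sign. That is, it gives a convex $n$-gon. We draw two consequences.

\begin{lemma}\label{double}
A vector of $W_z\cap\mu_z^\perp$ with two cyclically consecutive zero entries is zero.
\end{lemma}

\startproof
If the entries $j$ and $j+1$ vanish, the vector is a multiple of $i\mapsto\det(V_j,V_{j+1},V_i)$, with indices mod $n$. The remaining entries of the latter have one strict sign, so it is not orthogonal to $\mu_z$.
\endproof

\begin{lemma}\label{three}
Three linearly independent tame real $(1,1)$-solutions of a web are the homogeneous coordinates of a convex orbit.
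\end{lemma}

\startproof
They are independent on each level. By Lemma \ref{signs}, applied to the time translates of the web, they span a positive $3$-plane on each level. So each $P^t$ is convex. Equation \ref{system} puts $P^{t+1}_j$ on both of the diagonals in Equation \ref{map}.
\endproof

\subsection{The Closing Conditions}\label{conditions}

Near an unmarked point of $\Sigma$, normalize the solution $\psi(p)$ so that it is holomorphic and nonzero, and real on $\partial\Omega$. The identity $\sum_j\arg f^t_j=nu$ has these consequences.
\begin{itemize}
\item If $p\in BB'$, then each level of $\psi(p)$ has one strict sign. So $\psi(p)$ is tame.
\item If $p\in\Omega$ and $u(p)=u_0$, then each level winds monotonically once around $0$ per period. So the real and imaginary parts of $\psi(p)$ are tame.
\item On an oval with $u=u_0$, away from a countable set, exactly two of the $f^t_j$ are negative on each level. By continuity, $\psi(p)$ is tame and mixed on the whole oval.
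\end{itemize}

Now suppose the web comes from a convex orbit. The coordinates of $V$ are tame, so at level $0$ they span $W_1$. Dropping the superscript $0$, we conclude that
\begin{equation}\label{kill}
K(1,1)\,W_1=0.
\end{equation}
Let $p_0$ be the point of the outer circle where $X=0$.

\begin{lemma}[Closing]\label{close}
The marked domain of a convex orbit has these properties.
\begin{enumerate}
\item $p_0\in BB'$ and $Y(p_0)=0$. Also $Y(p)=iv_0$ whenever $X(p)=iu_0$.
\item If $iu_0$ is the tip of a slit, then $dY=0$ at the point over it.
\item Suppose that two points $p_1\ne p_2$ of an oval lie over $iu_0$, and that $dY/dX$ takes different values at them. Then $\psi(p_0),\psi(p_1),\psi(p_2)$ give a basis of $W_1$.
\end{enumerate}
\end{lemma}

\startproof
Apply to $V$ a linear functional that is positive on level $0$. For the resulting solution, Equation \ref{fg} gives $c_j/a_j<\psi'_{j+1}/\psi'_j<d_j/b_j$. Taking the product gives $z(B)<1<z(B')$. So $p_0\in BB'$, and $K_1(1)$ is invertible.

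Suppose $X(p)$ is $0$ or $iu_0$. Then $z(p)=1$, and $\psi(p)\in W_1\otimes\C$ by tameness. Both $K(1,1)$ and $K(1,w(p))$ kill $\psi(p)$, so $w(p)=1$. Thus $Y(p)\equiv kX(p)$ mod $2\pi i$. Since $0\le v\le\pi$, this proves Statement 1.

Let $p\ne q$ vary on one oval, with $X(p)=X(q)\to iu_0$, and suppose that $\psi(p)$ and $\psi(q)$ have the same limit. We have
$$K(z,w(p))\,(\psi(p)-\psi(q))=(w(q)-w(p))\,K_1(z)\psi(q).$$
The vector $\psi(p)-\psi(q)$ lies in $W_z$. The restriction of $K(z,w(p))$ to $W_z$ tends to $0$, by Equation \ref{kill} and the continuity of $W_z$. Hence
\begin{equation}\label{small}
|w(p)-w(q)|=o(\|\psi(p)-\psi(q)\|).
\end{equation}

At a tip, take a local coordinate $\omega$ with $X=iu_0\pm\omega^2$, and let $p,q$ be the points $\omega,-\omega$. Equation \ref{small} gives $dw=0$ at the tip. This proves Statement 2.

In Statement 3, suppose $\psi(p_1)$ and $\psi(p_2)$ are proportional. Normalize them to be equal and use $X$ as a coordinate at both points. Equation \ref{small} says that the two values of $dw/dX$ agree, contrary to hypothesis. So these two vectors are independent. They are orthogonal to $\mu_1$, and $\psi(p_0)$ is not.
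\endproof

\section{The Shape of the Domain}\label{shape}

\subsection{Overview}

In this chapter $n-2k$ divides $k-1$, and $\Omega$ comes from a convex orbit. By Lemma \ref{arith}, all the labels lie in the closed triangle $OSE$. There are two cases, according to whether or not $iu_0$ lies on a slit, strictly between its tips.

Both cases use the argument principle in the following form. In the coordinate $x$, the domain $\Omega$ is the upper half plane minus some radial slits. By reflection, $y$ extends to the sphere minus these slits and their mirror images, with one zero and one pole. We will build from $y$ a meromorphic function $\phi\not\equiv0$ on such a slit sphere, real on the real axis. The {\it index\/} of a slit is the winding number of $\phi$ along a tight counterclockwise loop around it. Mirror slits have equal indices, and
\begin{equation}\label{index}
\#\{{\rm zeros}\}+\sum{\rm indices}=\#\{{\rm poles}\}.
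\end{equation}

Near each point $x_*$ of a slit, on each side, our functions are convergent power series in $(x-x_*)^{1/2}$. So we can compute an index by following the slit and making small detours around the zeros of $\phi$. A detour through an angle $\theta$ around a zero of order $m$ adds $m\theta>0$ to $\arg\phi$. A stretch where $\phi$ is real and nonzero adds nothing. A stretch where $\im\phi\ne0$ adds at least $-\pi$.

\subsection{The Disk Case}

\begin{lemma}\label{disk}
If $iu_0$ lies in $X(\Omega)$ or is the tip of a slit, then there are no slits.
\end{lemma}

\startproof
Let $y_0(x)=(x-\kappa)/(1-\kappa x)$, where $\kappa\in(0,1)$ is chosen so that $y_0(e^{iu_0})=e^{iv_0}$. This map preserves the upper half plane and fixes $\pm1$. When $\arg x=u$, we have
$$\cot\arg y_0(x)=\frac{(1+\kappa^2)\cos u-\kappa(|x|+|x|^{-1})}{(1-\kappa^2)\sin u}.$$
Hence $\arg y_0(x)\ge\arg y_0(e^{iu})$, with equality only when $|x|=1$. The function $\arg y_0(e^{iu})$ has derivative $(1-\kappa^2)/(1-2\kappa\cos u+\kappa^2)$, so it is strictly concave on $[0,\pi]$. Its graph passes through $O,S,E$. Therefore every label other than $S$ lies strictly below the graph.

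Let $\phi=y/y_0-1$. We have just shown that $\im\phi<0$ at every point of every slit in the upper half plane, except possibly at $x=e^{iu_0}$. Suppose there is a slit. Then $\phi\not\equiv0$, and the slits in the upper half plane that avoid $e^{iu_0}$ have index $0$.

By Lemma \ref{close}, $\phi$ vanishes at $x=1$ and at $x=e^{\pm iu_0}$. If $e^{iu_0}$ is a tip, the same lemma shows that $\phi$ vanishes there to order at least $1$. The change of argument around that slit is then at least $2\pi-\pi$, so its index is at least $1$. In either case the left side of Equation \ref{index} is at least $3$. But $\phi$ has at most $2$ poles. This is a contradiction.
\endproof

\subsection{The Annulus Case}

Now suppose that $iu_0$ lies strictly between the tips of a slit. Let $\Gamma$ be the corresponding oval and let $p_1,p_2\in\Gamma$ be the points over $iu_0$. By Lemma \ref{close}, $Y(p_1)=Y(p_2)=iv_0$. So $\Gamma$ has label $S$.

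\begin{lemma}\label{annulus}
The following statements hold.
\begin{enumerate}
\item The only pair of distinct points of $\Gamma$ with the same $(X,Y)$ is $\{p_1,p_2\}$. The values of $dY/dX$ at $p_1$ and $p_2$ differ.
\item $\Gamma$ is the only oval.
\item If $p\in\Omega$ and $u(p)=u_0$, then $v(p)>v_0$.
\end{enumerate}
\end{lemma}

We need a new coordinate and a preliminary count. Let
$$H=Y+\rho X-i\pi,\qquad \rho=(\pi-v_0)/u_0>0.$$
Then $\im H=0$ exactly when $\sigma$ lies on the line $CS$. By Lemma \ref{count}, $H$ identifies $\Omega$ with the strip $-\pi<\im\zeta<\rho\pi$ minus disjoint horizontal cuts. There is a bounded cut for each oval. There are also two real rays $(-\infty,\zeta_-]$ and $[\zeta_+,\infty)$, covered twice by the arcs $AB$ and $B'A'$. The cut for $\Gamma$ is a real interval $[e_-,e_+]$. The map $\sigma$ is a continuous function of $\zeta$ on the whole closed strip.

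Let $G$ be the set of $\zeta$ such that both $\zeta$ and $\overline\zeta$ lie in $H(\Omega)$. This set is open and connected. On it we have the holomorphic function
$$\Theta(\zeta)=X(\zeta)-\overline{X(\overline\zeta)}.$$

\begin{lemma}\label{two}
For $0<\tau<u_0$, the equation $\Theta=2i\tau$ has exactly $2$ solutions in $G$, counted with multiplicity.
\end{lemma}

\startproof
Let $s$ be the point of the open segment $CS$ with first coordinate $\tau$. Solutions correspond to pairs $p,q\in\Omega$ such that
\begin{equation}\label{pair}
\re X(p)=\re X(q),\qquad\re Y(p)=\re Y(q),\qquad\sigma(p)+\sigma(q)=2s.
\end{equation}

These pairs avoid fixed neighborhoods of the marked points. Indeed, if one of $p,q$ is near a marked point, so is the other. But $\im H(p)=-\im H(q)$, whereas in $\Omega$ we have $\im H>0$ near $A,A'$ and $\im H<0$ near $B,B'$.

Next we show that Equation \ref{pair} has no solution in unmarked points with $p\in\partial\Omega$. The same will then hold for $q$. The divisibility condition gives $n<3k$, so $v_0>\pi/2$. Also $u_0<\pi/2$. Thus $\sigma(p)=O$ would give $v(q)>\pi$, and $\sigma(p)=E$ would give $u(q)<0$.

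So $\sigma(p)$ is $C$ or a label. In both cases $\sigma(p)\ne s$, and the line through $\sigma(p),s,\sigma(q)$ strictly separates $O$ from $E$. For a label, this holds because the triangle $OSE$, apart from $O$ and $E$, lies in the open angle $OsE$. Choose $(\alpha,\beta)\ne(0,0)$ so that $\alpha u+\beta v$ is constant on this line. Then $\alpha X+\beta Y$ takes the same value at $p$ and $q$. This value is already taken twice, with multiplicity, on the oval or arc containing $p$. The point $q$ is not on this oval or arc, since $\sigma(q)\ne\sigma(p)$. This contradicts Lemma \ref{count}.

It follows that the solutions stay in a compact subset of $G$ when $\tau$ stays in a compact subset of $(0,u_0)$. So their number is finite and constant. We compute it as $\tau\to0$. The limits of $p$ and $q$ have $\sigma=C$ and the same value of $X$, so they coincide. Since $\im H(p)=-\im H(q)$, the common limit is a critical point of $H$. That is, it lies over $\zeta_-$ or $\zeta_+$. Near such a point write $H=\zeta_\pm\pm\omega^2$, with $\Omega$ given by $\im\omega>0$. Then $\Theta=X(\omega)-X(-\omega)$. Here $X$ is real for real $\omega$, and $X'(0)>0$ because $u>0$ in $\Omega$. So each of the two points contributes exactly one solution for small $\tau>0$.
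\endproof

\noindent{\bf Proof of Lemma \ref{annulus}:}
On the real axis, $u(\zeta_\pm)=0$ and $u(e_\pm)=u_0$. A real point with $u=\tau\in(0,u_0)$ is not on a cut, since no label lies on the open segment $CS$. Such a point solves $\Theta=2i\tau$. By Lemma \ref{two} and the intermediate value theorem, there is exactly one such point in $(\zeta_-,e_-)$ and exactly one in $(e_+,\zeta_+)$, and there are no other solutions.

The nonconstant function $\Theta-2iu_0$ extends analytically to $\Gamma$. There it takes the real values $X(p)-X(p^*)$, where $p^*$ is the point on the other side of the cut. It vanishes at the two points over $e_\pm$, and at $p_1$ and $p_2=p_1^*$.

Near a zero of order $m$, this function has the form $\pm\omega^m$, with $\Omega$ given by $\im\omega>0$. For small $\epsilon>0$ it takes the value $-i\epsilon$ there $m/2$ times if $m$ is even, and $(m\mp1)/2$ times if $m$ is odd. The signs at the zeros of odd order alternate around $\Gamma$. Hence the number of solutions of $\Theta=2iu_0-i\epsilon$ that converge to $\Gamma$ as $\epsilon\to0$ is half the total order of the zeros.

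By Lemma \ref{two}, the four zeros we listed are simple and there are no others. Simplicity at $p_1$ says that $dX/dH$ differs at $p_1$ and $p_2$. This proves Statement 1.

We also learn that the two real solutions converge to $e_-$ and $e_+$ as $\tau\to u_0$. By the intermediate value theorem, $u<u_0$ on $(\zeta_-,e_-)$ and on $(e_+,\zeta_+)$. So $\sigma$ maps the real axis into the segment $CS$, and $\Gamma$ is the only oval with a real cut.

Consider $h_1\circ\sigma$ on the lower strip $-\pi\le\im\zeta\le0$. It vanishes on the bottom edge and is nonnegative on the real axis. Its lower limit at each end is nonnegative, because $u\to0$ at $B$ and $B'$. By the maximum principle and the oval principle, it is strictly positive inside the lower strip, including on any cuts there. Since labels have $h_1\le0$, there are no such cuts. The same argument, with $h_2$ and the ends $A,A'$, shows that there are no cuts inside the upper strip. This proves Statement 2.

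Finally, suppose $p\in\Omega$ has $u=u_0$ and $v\le v_0$. Then $\im H(p)\le0$. Equality is impossible, since $u<u_0$ at real points off the cuts. So $p$ is inside the lower strip, where $v>ku=v_0$. This contradiction proves Statement 3.
\endproof

\subsection{Symmetry}

\begin{lemma}\label{symm}
In the annulus case, the slit $X(\Gamma)$ is centered at $iu_0$.
\end{lemma}

\startproof
Suppose not. Enlarge the slit by adding its image under $X\mapsto-\overline X$, and enlarge the mirror slit likewise. On the complement, in the $x$-sphere, define
$$\phi(x)=y(x)\,y(1/x)-1.$$
In the upper half plane, $1+\phi=\exp\big(Y(X)+\overline{Y(-\overline X)}\big)$. This has argument $v(X)-v(-\overline X)\in(-\pi,\pi)$.

The loop around the enlarged slit has four stretches. Two of them are the sides of the overlap between the slit and its image, and on these $\phi$ is real. The other two go around the ends, and on these $\im\phi\ne0$ by Statement 3 of Lemma \ref{annulus}. In particular $\phi\not\equiv0$.

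On each side of the slit near $iu_0$, the function $Y-iv_0$ is a real power series in $X-iu_0$ with no constant term. The odd terms cancel in the formula for $1+\phi$. So $\phi$ has a zero of order at least $2$ on each side. The change of argument around the slit is therefore at least $4\pi-2\pi$, and the index is at least $1$. Since $\phi(1)=0$, the left side of Equation \ref{index} is at least $3$. Again $\phi$ has at most $2$ poles, a contradiction.
\endproof

\section{The Rigid Case}\label{rigid}

\subsection{Recovering the Polygon}

We keep the assumptions of \S\ref{shape} and show that $P^0$ is Poncelet. We work on level $0$. Recall that any basis of $W_1$ gives homogeneous coordinates for $P^0$, up to a projective transformation.

In the disk case, $\Sigma$ is the $x$-sphere and each $f_j$ has divisor $A-A'$. So $\psi_j=\gamma_jx^j$ for real constants $\gamma_j\ne0$. Setting $x=1$ and $x=e^{iu_0}$, we see that $W_1$ is spanned by $\gamma_j$, $\gamma_j\cos(2\pi j/n)$ and $\gamma_j\sin(2\pi j/n)$. Thus $P^0$ is projectively regular, and hence Poncelet.

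Now we treat the annulus case. By Lemmas \ref{close} and \ref{annulus}, the vectors $\psi(p_0),\psi(p_1),\psi(p_2)$ form a basis of $W_1$.

\begin{lemma}\label{once}
Each $f_j$ maps $\Gamma$ bijectively to $\R\cup\{\infty\}$.
\end{lemma}

\startproof
The map is a covering, since it has no critical points. Suppose its degree is at least $2$. The arc of $\Gamma$ lying over an initial segment of the slit grows from a point to all of $\Gamma$. At some intermediate stage its image wraps around exactly once. Its endpoints $p\ne q$ then satisfy $X(p)=X(q)$ and $f_j(p)=f_j(q)$.

Both $\psi(p)$ and $\psi(q)$ lie in $W_z\cap\mu_z^\perp$, so by Lemma \ref{double} they are proportional. If $w(p)\ne w(q)$, then $K_0(z)\psi(p)=0$. This says that $c_i\psi_i=a_{i+1}\psi_{i+1}$ for all $i$, which is impossible because $\psi(p)$ is nonzero and mixed. So $w(p)=w(q)$, and $Y(p)=Y(q)$. Lemma \ref{annulus} gives $\{p,q\}=\{p_1,p_2\}$. But $\psi(p_1)$ and $\psi(p_2)$ are independent.
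\endproof

Write $\Sigma=\C/(\Z+\tau\Z)$, with $\tau$ purely imaginary, so that the outer circle is $\R/\Z$ and $p_0=0$. By Lemma \ref{symm}, the map $X\mapsto-\overline X$ is an anticonformal involution of $\Omega$ fixing $p_0$. It must be $p\mapsto-\overline p$. It fixes $p_1,p_2$ and exchanges $A,A'$. So, for some real $\delta$,
$$\{p_1,p_2\}=\Big\{\frac\tau2,\frac{1+\tau}2\Big\},\qquad A=\frac{1+\delta}2,\qquad A'=\frac{1-\delta}2.$$

By Lemma \ref{double}, $\psi_j$ and $\psi_{j+1}$ have no common zero on $\Gamma$. By Lemma \ref{once}, each $\psi_j$ therefore has a single zero $q_j$ on $\Gamma$, and $(f_j)=A-A'+q_{j+1}-q_j$. Abel's theorem gives $q_j=\tau/2-s-j\delta$ for some real $s$.

Let $\theta_1,\theta_2,\theta_3,\theta_4$ be the Jacobi theta functions, vanishing respectively at $0,\frac12,\frac{1+\tau}2,\frac\tau2$. Comparing divisors, we find that, up to a factor independent of $j$,
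$$\psi_j(p)=\gamma_j\left(\frac{\theta_2(p-\delta/2)}{\theta_2(p+\delta/2)}\right)^j\theta_4(p+s+j\delta),$$
for real constants $\gamma_j\ne0$. Up to constant factors, $\theta_2(p+\tau/2)=e^{-i\pi p}\theta_3(p)$ and $\theta_4(p+\tau/2)=e^{-i\pi p}\theta_1(p)$. Also $\theta_2$ and $\theta_3$ are even, $\theta_3$ has period $1$, and $\theta_1(p+1/2)=\theta_2(p)$. Evaluating at $p=0,\frac\tau2,\frac{1+\tau}2$, we see that $W_1$ is spanned by
$$\gamma_j\theta_4(s+j\delta),\qquad\gamma_j\theta_1(s+j\delta),\qquad\gamma_j\theta_2(s+j\delta).$$
The quotients $\theta_1(p)/\theta_4(p)$ and $\theta_2(p)/\theta_4(p)$ are constant multiples of $\sn(2{\bf K}p)$ and $\cn(2{\bf K}p)$. So $P^0$ is projectively equivalent to a Jacobi polygon. By Lemma \ref{jacobi}, it is Poncelet. This proves that $(n,k)$ is rigid when $n-2k$ divides $k-1$.

\subsection{Proof of Theorem \ref{forward}}

The forward orbit gives a web defined for $t\ge0$. Rescale it as in Lemma \ref{bounded}. Given times $t_i\to\infty$, pass to a subsequence so that the time translates converge to a web, and so that the $3$-planes spanned by the coordinates of $V^{t_i}$ converge to a $3$-plane $W$.

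Each vector of $W$ extends to a $(1,1)$-solution of the limit web. Every level of this solution is a limit of vectors with at most $2$ sign changes, so the solution is tame. By Lemma \ref{three}, $W$ defines a polygon in a convex orbit. We have just proved that such a polygon is Poncelet. Choosing convergent bases for the $3$-planes gives the convergence modulo projective transformations.

\section{The Flexible Case}\label{flexible}

\subsection{A Strip with Three Slits}

Suppose that $\gcd(n,k)=1$ and that $n-2k$ does not divide $k-1$. By Lemma \ref{arith}, there is an admissible point $(u_1,v_1)$, with $u_1>u_0$, strictly above the line $SE$.

\begin{lemma}\label{exist}
There is a marked domain with $3$ ovals such that $X(\Omega)$ is invariant under $X\mapsto-\overline X$ and $Y(-\overline X)=-\overline{Y(X)}$. One slit is centered at $iu_0$ and has label $S$. The other two miss the imaginary axis.
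\end{lemma}

\startproof
Take parameters $\ell,\beta>0$ and $\xi\ge1$ and $0\le\epsilon<1$. From the strip $0<\im X<\pi$ remove the slits
$$[-\ell,\ell]+iu_0,\qquad \pm[\xi-\epsilon,\xi+\epsilon]+iu_1.$$
We omit the last two when $\epsilon=0$. Let $v$ be the bounded harmonic function that equals $0$ on $(-\beta,\beta)$, equals $\pi$ on the rest of the two edges, and is constant on each slit with zero flux around it. Zero flux means that $v$ is the imaginary part of a single-valued holomorphic function $Y$.

The fluxes depend affinely on the constants assigned to the slits. The linear part of this dependence is injective, by the maximum principle and the oval principle. So $v$ exists and is unique. The same principles give $0<v<\pi$. By uniqueness, $v(-\overline X)=v(X)$. Put
$$F_0=v(iu_0)-v_0,\qquad F_1=v(\xi+iu_1)-v_1.$$
We want $F_0=F_1=0$.

For fixed $\ell$, these functions are continuous in $(\beta,\xi,\epsilon)$, even at $\epsilon=0$. To see this, take a convergent sequence of parameters, and pass to a subsequence along which the functions $v$ and their values on the slits converge. By Schwarz reflection the limit has the correct boundary values, except possibly at finitely many points, and it has zero fluxes. If a slit shrinks to a point, the singularity there is removable. Moreover the value on that slit lies between the extreme values of $v$ on any small circle around it, so it converges to the value of the limit at that point. Uniqueness now identifies the limit.

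First let $\epsilon=0$. The domain is then an annulus, and in its round model $v(iu_0)$ is the mean of $v$ over the outer circle. So $v(iu_0)$ decreases strictly from $\pi$ to $0$ as $\beta$ increases. For each $\ell$ there is thus a unique $\beta_0$ with $F_0=0$. Take $\beta=\beta_0$. On the rectangle $|\re X|<\ell$, $u_0<u<\pi$, the bounded function $v$ equals $v_0$ on the bottom and $\pi$ on the top. As $\ell\to\infty$, therefore, $v(1+iu_1)$ tends to the height of the line $SE$ over $u_1$, which is less than $v_1$. Fix $\ell$ so that $F_1<0$ at $\xi=1$. Since $v\to\pi$ at the ends of the strip, there is some $\xi_1>1$ at which $F_1>0$.

Consider a thin rectangle $|\beta-\beta_0|\le\eta$, $1\le\xi\le\xi_1$. The function $F_0$ has strictly opposite signs on one pair of opposite sides, and $F_1$ on the other pair. This persists for small $\epsilon>0$. By the Poincar\'e--Miranda theorem, $F_0$ and $F_1$ have a common zero in the rectangle.

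For these parameters, let $A,B,B',A'$ be the points $X=-\infty,-\beta,\beta,+\infty$, and normalize $Y(0)=0$. The jumps of $v$ at $\mp\beta$ give $e^Y$ a simple zero at $B$ and a simple pole at $B'$. All the requirements are now met.
\endproof

Let $p_0$ be the point where $X=0$, and let $p_1,p_2$ be the points over $iu_0$. The symmetry makes $\re Y$ vanish on the imaginary axis. Hence $Y(p_1)=Y(p_2)=iv_0$.

\subsection{Building the Orbit}\label{build}

Let $\Sigma$ be the double of this domain. It is a real curve of genus $3$. The functions $z=e^{nX}$ and $w=e^{Y-kX}$ are real on $\partial\Omega$, because the labels are admissible. So they extend to $\Sigma$, with divisors as in Equation \ref{divisors}. Both equal $1$ at $p_0,p_1,p_2$.

Choose a divisor $D$ consisting of one point on each oval, avoiding $p_1$ and $p_2$. For a divisor $\nu$ supported on the marked points, let $L(\nu)$ be the space of real meromorphic functions $f$ with $(f)+D-\nu\ge0$. By Riemann--Roch, $\dim L(\nu)\ge1-\deg\nu$. The divisor of a real function has even degree on each real circle. So, for nonzero $f\in L(\nu)$, the effective divisor $(f)+D-\nu$ has odd degree on each oval. Its total degree is $3-\deg\nu$. We use two cases.
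\begin{itemize}
\item If $\deg\nu=0$, this divisor consists of one point on each oval. Hence $f(p_0)\ne0$, and $L(\nu)$ is a line.
\item If $\deg\nu=-1$, this divisor has one more point. It must be real, so by parity it lies on the outer circle. By the first case $\dim L(\nu)=2$. Every point of the outer circle occurs as the extra point for some $f$, so no point of this circle occurs for all $f$. The extra point therefore gives a homeomorphism from the projective line of $L(\nu)$ to the outer circle.
\end{itemize}

Let $\nu^t_j=j(A-A')+t(A'-B')$, and let $\psi^t_j\in L(\nu^t_j)$ be the function with $\psi^t_j(p_0)=1$. Write $(\psi^t_j)=\nu^t_j+D^t_j-D$. By uniqueness, $\psi^t_{j+n}=z\psi^t_j$.

The four functions
$$\psi^t_j,\qquad\psi^{t+1}_j,\qquad\psi^{t+1}_{j+1},\qquad w\psi^t_{j+k}$$
lie on the affine line $f(p_0)=1$ in $L(\nu^t_j-B')$. Their extra points are $B',A',A,B$. These occur in this order on the outer circle minus $p_0$, so the four functions occur in this order on the affine line. Hence Equation \ref{system} holds, with constant $n$-periodic matrices having positive entries and determinants.

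The functions $\psi_j,\psi_{j+1},w\psi_{j+k}$ are linearly independent, as their orders at $A'$ and $B'$ show. So the two four-term relations on each level are proportional, and Equation \ref{web} holds. We have a web.

\begin{lemma}\label{orbit}
The vectors $V^t_j=(\psi^t_j(p_0),\psi^t_j(p_1),\psi^t_j(p_2))$ define a convex orbit.
\end{lemma}

\startproof
The function $f^t_j=\psi^t_{j+1}/\psi^t_j$ has divisor $A-A'+D^t_{j+1}-D^t_j$. Its poles are real and simple, with at most one on each circle. A circle containing a pole maps onto $\R\cup\{\infty\}$. By counting degree, these circles map bijectively and make up the whole preimage of $\R\cup\{\infty\}$. But all four real circles lie in this preimage. So $D^t_j$ and $D^t_{j+1}$ are disjoint, $f^t_j$ is injective on each circle, and $f^t_j$ is never real in $\Omega$.

Like $x$, the function $f^t_j$ increases from $0$ to $\infty$ along the arc from $A$ to $A'$ through $p_0$. Hence $\im f^t_j>0$ on $\Omega$ and $\sum_j\Log f^t_j=nX$. As in \S\ref{conditions}, $\psi(p_1)$ and $\psi(p_2)$ are tame and mixed. They are independent, because $\psi^0_0,\psi^0_1$ have no common zero at these points and $f^0_0(p_1)\ne f^0_0(p_2)$. They are orthogonal to $\mu_1$, and the tame solution $\psi(p_0)\equiv1$ is not. Now Lemma \ref{three} applies.
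\endproof

\subsection{The Orbit is not Poncelet}\label{notponcelet}

Suppose that $P^0$ is Poncelet. By Lemma \ref{jacobi}, the polygons $(P^2_j)$ and $(P^0_{j+k-1})$ are projectively equivalent. The coefficients in Equation \ref{level} are determined by the polygon, up to scaling the equations and the unknowns by periodic constants. By \S\ref{curve}, the kernel of $K^t$ is a line at all but finitely many points of the curve. Hence $f^2_j$ is a constant multiple of $f^0_{j+k-1}$. Comparing poles gives $D^2_j=D^0_{j+k-1}$. So the function
$$F=\frac{\psi^2_j}{w\,\psi^0_{j+k-1}}$$
has divisor $A+A'-B-B'$, and degree $2$.

Extend the reflection $X\mapsto-\overline X$ to $\Sigma$ and compose it with conjugation. This gives a holomorphic involution $\iota$, which exchanges $A,A'$ and exchanges $B,B'$. It also exchanges the two halves of $\Sigma$. So it has exactly $4$ fixed points: $p_0,p_1,p_2$, and the point where $X=i\pi$.

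The functions $F$ and $F\circ\iota$ have the same divisor and agree at $p_0$, so they are equal. Thus $\iota$ is the deck involution of $F$. By the Riemann--Hurwitz formula in genus $3$, it has $8$ fixed points. This contradiction shows that $(n,k)$ is not rigid.

\subsection{Common Factors}

It remains to treat the case $g=\gcd(n,k)>1$. Here we can write the examples down. Choose a nonconstant $g$-periodic sequence $\alpha_j$, very close to $\pi/n$ and with mean $\pi/n$. Put
$$e_j=1+i\tan\alpha_j,\qquad \beta=1+i\tan(\pi k/n).$$
Define $\Pi_j$ by $\Pi_0=1$ and $\Pi_{j+1}=e_j\Pi_j$. Define points of $\C$ by
$$P^t_j=\overline\beta^{\,-t}\;\Pi_j\big/\,\overline{\Pi_{j-t}}.$$
Then $P^t_{j+g}=e^{2\pi ig/n}P^t_j$. So $P^t$ is a closed $n$-gon, and $P^t_{j+k}=(\beta/\overline\beta)P^t_j$. Setting $Q=P^t_j/\overline\beta$, we have
$$P^t_j=Q\overline\beta,\qquad P^{t+1}_j=Q\,\overline{e_{j-t-1}},\qquad P^{t+1}_{j+1}=Qe_j,\qquad P^t_{j+k}=Q\beta.$$
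These four points lie on the line $Q(1+i\R)$. The polygon $P^{t+g}$ is similar to $P^t$, so only finitely many shapes occur. All are close to regular, and hence convex. Thus $\{P^t\}$ is a convex orbit.

The polygon $P^0$ is inscribed in the unit circle, and its sides subtend the angles $2\alpha_j$. It has rotational symmetry of order $n/g\ge3$. A conic tangent to all its sides would be unique, hence invariant under this rotation, hence a circle about the origin. This would make all the $\alpha_j$ equal. So $P^0$ is not Poncelet, and the proof of the Main Theorem is complete.

\end{document}
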